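\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Gr}{\mathit{Gr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Rm}{\operatorname{Rm}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\newtheoremstyle{colon}{8pt}{8pt}{}{}{\bfseries}{:}{ }{}
\theoremstyle{colon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\epf}{$\;\;\blacksquare$\medskip}

\begin{document}

\begin{center}
{\Large\bf Periods and the spectrum of Ricci-flat K3 surfaces.}
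\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\hspace{0.1\linewidth}\begin{minipage}[t]{0.78\linewidth}
{\bf Abstract.} Let $g$ be any Ricci-flat metric on a K3 surface, and let
$\lambda_j$ be the non-zero eigenvalues of its Laplacian on functions.
We compute the regularized sum $\sum 1/\lambda_j$ exactly, in terms of the
periods of $g$. It is the theta integral of $(E_4-\widehat E_2^{\,2})/\eta^{24}$
for the K3 lattice. We also express the regular part of the Green function
on the diagonal through the curvature and the periods. The proof uses the
action of quaternions on eigenforms, which leads to a closed system of
differential equations on the period space.
\end{minipage}

\section{Introduction.}\label{intro}

In \cite{V}, Verbitsky shows how much of the Hodge theory of a compact
hyperk\"ahler manifold can be read from its periods. His tools are the action
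of quaternions on harmonic forms and a density argument in the period space.
The results of \cite{V} concern the kernel of the Laplacian. Here we use
the same two tools to study its non-zero eigenvalues, in real dimension four.

Let $M$ be the K3 manifold, $\Lambda=H^2(M,\Z)$, and $q(v)=\frac12\int_M v^2$.
A Ricci-flat metric $g$ on $M$ is hyperk\"ahler. Its {\bf period} is the positive
3-plane $P\subset H^2(M,\R)$ spanned by the three K\"ahler classes. Throughout the
paper, $g$ has volume 1. By the Torelli theorem, $P$ determines $g$, and hence the
eigenvalues $0<\lambda_1\leq\lambda_2\leq\dots$ of the Laplacian on functions.
This gives no way to compute them, because $g$ comes from Yau's existence
theorem \cite{Y}.

The zeta function $\zeta(s)=\sum\lambda_j^{-s}$ is regular at $s=1$, since the
scalar curvature vanishes. Its value there is the regularized trace of the Green operator:
\[
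 \zeta(1)=\lim_{t\to0}\bigg(\sum_j\frac{e^{-t\lambda_j}}{\lambda_j}
 -\frac1{16\pi^2t}\bigg).
\]
Unlike the heat coefficients, this number changes when a single eigenvalue is changed.

Let $\tau=\tau_1+i\tau_2$ lie in the upper half-plane. Let $E_2$, $E_4$ be the
Eisenstein series with constant term 1, let $\widehat E_2=E_2-3/(\pi\tau_2)$, and let
$\eta$ be the Dedekind function. Denote by $v_P$ the orthogonal projection of $v$ to $P$, and put
\[
 \Theta_P(\tau)=\sum_{v\in\Lambda}\exp\big(-2\pi i\,q(v)\,\tau-4\pi\tau_2\,q(v_P)\big).
\]
Let $\mathcal F_T$ be the part $\tau_2\leq T$ of the standard fundamental domain of $SL(2,\Z)$.
Our main result is the following.

\begin{theorem}\label{main}
For every Ricci-flat metric of volume 1 on $M$, with period $P$,
\[
 \zeta(1)=\frac1{1152\,\pi}\,\lim_{T\to\infty}\bigg(
 \int_{\mathcal F_T}\frac{E_4-\widehat E_2^{\,2}}{\eta^{24}}\;\Theta_P\;
 \frac{d\tau_1\,d\tau_2}{\sqrt{\tau_2}}\;-\;576\sqrt T\bigg).
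\]
\end{theorem}

There is a pointwise version. Let $G$ be the Green operator and $m(p)$ the
value at $s=1$ of the local zeta function. Thus $m$ is the regular part of the
Green function on the diagonal. Let $\epsilon=|\Rm|^2/32\pi^2$ be the Euler density.

\begin{theorem}\label{robin}
We have $m=\zeta(1)+\frac1{12}\,G\epsilon$, where the constant $\zeta(1)$
is given by Theorem \ref{main}.
\end{theorem}

Theorem \ref{main} also describes $\zeta(1)$ near every orbifold degeneration, to all orders.
A class $\delta\in\Lambda$ with $q(\delta)=-1$ is represented, in a suitable
induced complex structure, by a holomorphic curve of area $A_\delta=2\sqrt{q(\delta_P)}$.

\begin{corollary}\label{orbifold}
Let $P_0$ be any positive 3-plane. Then the function
\[
 \zeta(1)+\frac1{48\pi}\sum_{\pm\delta}\big(A_\delta+A_\delta^3\big)
\]
extends smoothly to a neighbourhood of $P_0$. The sum runs over the
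pairs $\pm\delta$ with $q(\delta)=-1$ and $\delta\perp P_0$.
\end{corollary}

The idea that spectral invariants of K3 surfaces should be automorphic goes back to
Jorgenson and Todorov \cite{JT} and to Harvey and Moore \cite{HM}. Borcherds \cite{Bor}
developed the theta integrals used here. He considered the integral of $E_4/\eta^{24}$
as a function of a Ricci-flat K3 metric, in connection with determinants of
Laplacians. The closest theorem known to us is due to Yoshikawa \cite{Yos}. He identified the
{\it equivariant} analytic torsion of a K3 surface with an antisymplectic involution
with the norm of an automorphic form. Theorem \ref{main} requires no symmetry and no polarization,
and it holds on the whole 57-dimensional moduli space. In a different direction,
\cite{KTZ} and \cite{FXY} construct expansions of the metric itself near flat orbifolds.

An auxiliary role is played by the quartic form
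\[
 F(\alpha)=\int_M|\alpha|^2\,G|\alpha|^2
\]
on harmonic anti-self-dual forms. String duality predicts that $F$ is a theta integral
of $\eta^{-24}$, and supersymmetry predicts a differential equation for it
(Kiritsis, Obers and Pioline \cite{KOP}; Lin, Shao, Wang and Yin \cite{LSWY}).
We need this formula, so we prove it, but the idea belongs to these authors.
The relations between eigenforms of different degrees on a self-dual background
are also known from physics (\cite{HP}; see \cite{BCCL} for instantons).

The main new step is Theorem \ref{zeta-eq}. It says that certain second derivatives
of $\zeta(1)$ in the period space are given by $\zeta(1)$ and the trace of $F$.
All curvature terms cancel in this identity. We then prove that the resulting
system has only one admissible solution.

Our result has two limitations. It computes one spectral invariant, and falls short of determining
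the individual eigenvalues or the determinant. It is also confined to dimension four,
because Lemma \ref{bases} fails for the higher-dimensional manifolds studied in \cite{V}.

\bigskip
\centerline{\large\bf Contents:}

\begin{itemize}
\item Section \ref{periods} recalls the period space. It contains many hyperbolic 3-spaces,
and we compute the variation of the Laplacian along them.
\item In Section \ref{quat}, quaternions produce bases of 1-forms and anti-self-dual
forms from the eigenfunctions. This gives two sum rules and the formula for $m$ in Theorem \ref{robin}.
\item Section \ref{equations} contains the differential equations for $F$ and $\zeta(1)$.
\item In Section \ref{walls} we estimate both functions when a $(-2)$-sphere shrinks.
\item Section \ref{theta} uses no metrics. It shows that theta integrals satisfy the same equations.
\item In Section \ref{compF} we compute $F$ by a density argument.
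\item In Section \ref{compZ} we prove Theorem \ref{main} and Corollary \ref{orbifold}.
\end{itemize}

\section{Hyperk\"ahler metrics and hyperbolic spaces.}\label{periods}

Let $V=H^2(M,\R)$, with the form $\langle v,w\rangle=\frac12\int_M v\wedge w$ of
signature $(3,19)$, so that $q(v)=\langle v,v\rangle$. Let $\Gr$ be the space of positive 3-planes in $V$.
For $P\in\Gr$ and $v\in V$, put $r_v=\sqrt{q(v_P)}$.

\begin{definition}
A {\bf root} is a class $\delta\in\Lambda$ with $q(\delta)=-1$. Its {\bf wall}
is the set $\{r_\delta=0\}\subset\Gr$. We denote by $\Gr^\circ$ the complement of all walls.
A point which lies on exactly one wall is called a {\bf simple wall point}.
\end{definition}

The walls have codimension 3 and form a locally finite family. Two distinct walls
are disjoint or meet in codimension 6. The following statement combines the theorem of Yau, the Torelli theorems
and the surjectivity of the period map.

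\begin{theorem}\label{torelli}
(\cite{Bes}, Chapter 12) The periods of Ricci-flat metrics of volume 1 are exactly the points of $\Gr^\circ$.
Locally, the metric can be chosen to depend smoothly on $P$. If an element of $O(\Lambda)$ maps
the period of one metric to that of another, then it is induced, up to sign, by an isometry.
\end{theorem}

In particular, $\zeta(1)$ is a smooth $O(\Lambda)$-invariant function on $\Gr^\circ$.

\begin{definition}
A {\bf pointed plane} is a pair $(P,x)$, where $P\in\Gr$, $x\in P^\perp$ and $q(x)=-1$.
Let $\mathcal P^\circ$ be the set of pointed planes with $P\in\Gr^\circ$.
The {\bf leaf} through $(P,x)$ is the sheet $\HH_W$ of the hyperboloid $q=-1$ in $W=P\oplus\R x$
which contains $x$. A point $x'\in\HH_W$ is identified with the pointed plane $(x'^\perp\cap W,\,x')$.
\end{definition}

A leaf is a hyperbolic 3-space of curvature $-1$. We denote by $\Box$ the Laplace--Beltrami operator
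along the leaves, with non-positive spectrum. Explicitly, take an orthonormal basis $e_1,e_2,e_3$ of $P$.
The {\bf $i$-th geodesic} through $(P,x)$ is
\begin{equation}\label{geod}
 e_i(t)=\cosh t\cdot e_i+\sinh t\cdot x,\qquad x(t)=\sinh t\cdot e_i+\cosh t\cdot x,
\end{equation}
with the other two basis vectors fixed. Then $\Box$ is the sum of the second derivatives along
these three geodesics. Functions of $P$ are regarded as functions of $(P,x)$.

Suppose that a leaf meets $\mathcal P^\circ$. Then no root is orthogonal to $W$, so each wall meets the leaf
in at most one point. On the leaf, $r_\delta$ is a positive multiple of the hyperbolic sine of the distance to this point.

\medskip

Now fix a hyperk\"ahler metric $g$, with volume form $\mu$, complex structures $I_1,I_2,I_3$
and K\"ahler forms $\omega_i=g(I_i\cdot,\cdot)$. The classes $e_i=[\omega_i]$ are orthonormal.
Integrals of functions are taken against $\mu$, and $(\cdot,\cdot)$ is the $L^2$ product.
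Let $\Delta=d^*d$. Let $G$ be the operator which kills constants and inverts $\Delta$ on their orthogonal complement.
Put $I_0=1$ and $d_if=g(I_i\nabla f,\cdot)$ for $i=0,\dots,3$.
For anti-self-dual forms we normalize the pointwise product by
\[
 (\alpha\cdot\beta)\,\mu=-\tfrac12\,\alpha\wedge\beta .
\]

Let $(P,x)\in\mathcal P^\circ$, and let $\alpha$ be the harmonic form of class $x$. It is anti-self-dual. Put
\[
 a=\alpha\cdot\alpha,\qquad \phi=Ga .
\]
Then $\int a=1$ and $\Delta\phi=a-1$. For $i=1,2,3$, define an endomorphism $A_i$ of $TM$ by
$\alpha=\omega_i(A_i\cdot,\cdot)$. It is symmetric and traceless, and $A_i^2=a$.
Let $D_i$ be the self-adjoint operator on functions given by
\[
 (D_if,f')=\int g(A_i\nabla f,\nabla f').
\]
We use the following identities, which are checked in an orthonormal frame.
Here $i=1,2,3$, the letter $H$ denotes the Hessian of $f$, and $\pm$ denote the self-dual and anti-self-dual parts.
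\begin{gather}
 dd_if(\cdot,I_i\cdot)=H+H(I_i\cdot,I_i\cdot),\qquad
 \sum_{l=0}^3H(I_l\cdot,I_l\cdot)=-(\Delta f)\,g, \label{lin1}\\
 (dd_if)^+=-\tfrac12(\Delta f)\,\omega_i,\qquad
 \sum_{i=1}^3(dd_if)^-\!\cdot(dd_if)^-=|H|^2-\tfrac14(\Delta f)^2, \label{lin2}\\
 df'\wedge d_if\wedge\alpha=-g(A_i\nabla f,\nabla f')\,\mu. \nonumber
\end{gather}
Since $\alpha$ is closed, the last identity and Stokes' formula give
\begin{equation}\label{Di}
 \alpha\wedge dd_if=(D_if)\,\mu .
\end{equation}

\begin{lemma}\label{variation}
The metrics along the $i$-th geodesic can be chosen to have constant volume form. With this choice,
denoting derivatives by dots,
\begin{equation}\label{var1}
 \dot\Delta=-D_i,\qquad \dot a=2D_i\phi .
\end{equation}
Moreover, let $\ddot\Delta_i$ be the second derivative of $\Delta$ along the $i$-th geodesic. Then for every function $f$,
\begin{equation}\label{var2}
 \sum_{i=1}^3(\ddot\Delta_if,f)=\int(4a-1)|\nabla f|^2+4\,\nabla^2\phi\,(\nabla f,\nabla f).
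\end{equation}
\end{lemma}

\pf Fix $I_i$ and its holomorphic symplectic form. Let $\omega_i(t)$ be the Ricci-flat
K\"ahler form of class $e_i(t)$. It is smooth in $t$ and satisfies $\omega_i(t)^2=2\mu$.
Hence $\dot\omega_i$ is a closed primitive $(1,1)$-form of class $x(t)$; that is, $\dot\omega_i=\alpha$.

The form $\dot\alpha-\omega_i$ is exact and of type $(1,1)$, so it equals $dd_i\psi$ for a function $\psi$.
Differentiating $\alpha\wedge\omega_i=0$, we find $2-\Delta\psi=2a$. Therefore
\[
 \dot\alpha=\omega_i-2\,dd_i\phi .
\]
By \eqref{Di}, $\dot a\,\mu=-\alpha\wedge\dot\alpha=2(D_i\phi)\mu$.

We have $\dot g=g(A_i\cdot,\cdot)$. Put $H=\nabla^2\phi$. By \eqref{lin1},
\[
 \ddot g_i=g-2H-2H(I_i\cdot,I_i\cdot),\qquad \sum_i\ddot g_i=(2a+1)g-4H .
\]
The first two derivatives of the inverse metric are $-A_i$ and $2A_i^2-\ddot g_i$.
The sum of the second derivatives is $4a-1+4H$. Since $\mu$ is constant, it remains to differentiate
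$(\Delta f,f)=\int g^{-1}(df,df)$. \epf

\section{Quaternions and eigenfunctions.}\label{quat}

Let $f_1,f_2,\dots$ be real orthonormal eigenfunctions with the eigenvalues $\lambda_j>0$.
Let $h_1,\dots,h_{19}$ be an orthonormal basis of harmonic anti-self-dual forms, and put $\rho=\sum_c h_c\cdot h_c$.

\begin{lemma}\label{bases}
(compare \cite{HP})

(i) The forms $\lambda_j^{-1/2}d_if_j$, $i=0,\dots,3$, are an orthonormal basis in the space of 1-forms.

(ii) The forms $2\lambda_j^{-1}(dd_if_j)^-$, $i=1,2,3$, together with the $h_c$,
are an orthonormal basis in the space of anti-self-dual forms.

The forms built from $f_j$ are eigenforms of the Hodge Laplacian with eigenvalue $\lambda_j$.
\end{lemma}

\pf Since $\omega_i$ is coclosed, $\int g(I_i\nabla f,\nabla f')=0$ for $i=1,2,3$. This gives orthonormality in (i).
A 1-form $\beta$ orthogonal to all $d_if$ satisfies $d^*\beta=0$ and $(d\beta)^+=0$.
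It is then harmonic, and so it is zero.

Two exact 2-forms have zero intersection number. Hence their self-dual and anti-self-dual parts have equal
$L^2$ products, and orthonormality in (ii) follows from \eqref{lin2}. By (i), an anti-self-dual form orthogonal to all
$dd_if_j$ is coclosed, and therefore harmonic. Finally, $d$, the $I_i$ and the Hodge star commute with the Laplacian. \epf

\begin{corollary}\label{sumrules}
For every smooth function $f$,
\begin{align}
 \sum_{i=1}^3(D_if,\,GD_if)&=\int a\,|\nabla f|^2, \label{sum1}\\
 \sum_{i=1}^3(D_if,\,G^2D_if)&=\int af^2-\sum_c(f,\alpha\cdot h_c)^2. \label{sum2}
\end{align}
\end{corollary}

\pf Both are Parseval identities. The 1-form $\alpha(\nabla f,\cdot)$ has pointwise square norm $a|\nabla f|^2$.
Its product with $d_if_j$ is $(D_if,f_j)$ for $i=1,2,3$. For $i=0$ the product is zero, since $\alpha$ is coclosed.
This proves \eqref{sum1}. For \eqref{sum2}, expand the form $f\alpha$. By \eqref{Di}, its product with
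$2\lambda_j^{-1}(dd_if_j)^-$ is $-\lambda_j^{-1}(D_if,f_j)$. \epf

Let $K_t$ be the heat kernel on functions, and $\zeta(s,p)=\sum\lambda_j^{-s}f_j(p)^2$.
Since $g$ is scalar-flat, $K_t(p,p)=(4\pi t)^{-2}+O(1)$. Therefore the only pole of $\zeta(s,p)$ is at $s=2$,
and the residue does not depend on $p$. We put
\[
 m=\zeta(1,\cdot),\qquad n=\Delta\zeta(s,\cdot)\big|_{s=2}.
\]
Then $\int m=\zeta(1)$ and $\int n=0$. The Mellin transform gives
\begin{equation}\label{mheat}
 m(p)=\int_0^\infty\Big(K_t(p,p)-1-\frac1{(4\pi t)^2}\Big)\,dt .
\end{equation}

\begin{proposition}\label{local}
We have $m=\zeta(1)+\frac1{12}G\epsilon$ and $n=G(\epsilon-\rho)$.
\end{proposition}

\pf Let $c_0,c_1,c_+,c_-$ be the constant terms in the expansions of the pointwise heat traces on functions,
1-forms, self-dual forms and anti-self-dual forms. The bundle of self-dual forms has a parallel frame, so $c_+=3c_0$.
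The curvature is anti-self-dual, so the Pontryagin density is $-2\epsilon$.
The local Gauss--Bonnet and signature theorems (\cite{ABP}) read
\[
 2c_0-2c_1+c_++c_-=\epsilon,\qquad c_+-c_-=-\tfrac23\epsilon .
\]
Hence $4c_0-c_1=\frac16\epsilon$ and $c_--3c_0=\frac23\epsilon$.

Let $\Delta f=\lambda f$. The product rule and the Bochner formula give
\begin{equation}\label{bochner}
 |\nabla f|^2=\big(\lambda-\tfrac12\Delta\big)f^2,\qquad
 |\nabla^2f|^2=\big(\lambda-\tfrac12\Delta\big)^2f^2 .
\end{equation}
By Lemma \ref{bases} and \eqref{lin2}, the local zeta functions on 1-forms and on anti-self-dual forms are
\[
 4\zeta(s,\cdot)-2\Delta\zeta(s+1,\cdot)\quad\text{and}\quad
 3\zeta(s,\cdot)-4\Delta\zeta(s+1,\cdot)+\Delta^2\zeta(s+2,\cdot).
\]
At $s=0$, a local zeta function equals the constant heat coefficient minus the density of harmonic forms. Thus
\[
 c_1=4(c_0-1)-2\Delta m,\qquad c_--\rho=3(c_0-1)-4\Delta m+\Delta n .
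\]
We obtain $\Delta m=\frac1{12}(\epsilon-24)$ and $\Delta n=\epsilon-\rho-5$. Now apply $G$. \epf

\section{The differential equations.}\label{equations}

\begin{definition}
The {\bf Green energy} is the function $F(P,x)=(a,Ga)=\int|\nabla\phi|^2$ on $\mathcal P^\circ$.
For fixed $P$, it is the restriction of a homogeneous quartic polynomial in $x\in P^\perp$.
We denote by $\Tr$ the Euclidean Laplacian $\sum_c\partial^2/\partial x_c^2$ of the space $(P^\perp,-q)$,
acting on such polynomials.
\end{definition}

Differentiating $(\alpha\cdot\alpha,\,G(\alpha\cdot\alpha))$ twice, we get
\begin{equation}\label{trF}
 \Tr F=4\,(a,G\rho)+8\sum_c\big(\alpha\cdot h_c,\;G(\alpha\cdot h_c)\big).
\end{equation}

\begin{proposition}\label{F-eq}
$\Box F=15F$.
\end{proposition}

\pf Along the $i$-th geodesic, \eqref{var1} gives $\dot G=GD_iG$. Hence
\[
 \dot\phi=3\,GD_i\phi,\qquad \dot F=5\,(D_i\phi,\phi),\qquad
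 \ddot F=30\,(D_i\phi,GD_i\phi)-5\,(\ddot\Delta_i\phi,\phi).
\]
Integration by parts gives
\[
 \int\nabla^2\phi\,(\nabla\phi,\nabla\phi)=\tfrac12\int g\big(\nabla\phi,\nabla|\nabla\phi|^2\big)
 =\tfrac12\int(a-1)|\nabla\phi|^2 .
\]
Sum over $i$, using \eqref{sum1} and \eqref{var2}:
\[
 \Box F=30\int a|\nabla\phi|^2-5\int(6a-3)|\nabla\phi|^2=15F. \qquad\blacksquare
\]

The main result of this section is the following.

\begin{theorem}\label{zeta-eq}
On $\mathcal P^\circ$, we have $(\Box+1)\,\zeta(1)=-\frac1{24}\Tr F$.
\end{theorem}

\pf Introduce the symmetric matrix
\[
 w_{jk}=\frac1{\lambda_j\lambda_k}\sum_{i=1}^3(D_if_j,f_k)^2
\]
and the numbers
\[
 \sigma_{0j}=\int af_j^2,\qquad \sigma_{1j}=\frac1{\lambda_j}\int a|\nabla f_j|^2,\qquad
 \sigma_{2j}=\sum_c(f_j,\alpha\cdot h_c)^2 .
\]
Corollary \ref{sumrules} for $f=f_j$ says that
\begin{equation}\label{wsums}
 \sum_kw_{jk}=\sigma_{1j},\qquad \sum_kw_{jk}\frac{\lambda_j}{\lambda_k}=\sigma_{0j}-\sigma_{2j}.
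\end{equation}
Put $S_l(s)=\sum_j\sigma_{lj}\lambda_j^{-s}$. The series $S_2$ is entire, because the $\sigma_{2j}$ decay rapidly.
By \eqref{bochner}, $S_0(s)=(a,\zeta(s,\cdot))$ and $S_1(s)=S_0(s)-\frac12(a,\Delta\zeta(s+1,\cdot))$.
So both are meromorphic, and Proposition \ref{local} gives
\begin{equation}\label{Svalues}
\begin{gathered}
 S_0(1)=\zeta(1)+\tfrac1{12}(a,G\epsilon),\qquad
 S_1(1)=S_0(1)-\tfrac12\big(a,G(\epsilon-\rho)\big),\\
 S_2(1)=\sum_c\big(\alpha\cdot h_c,\;G(\alpha\cdot h_c)\big).
\end{gathered}
\end{equation}

\medskip
{\bf Step 1: the second variation of $\zeta(s)$.} For $\chi(\lambda)=e^{-t\lambda}$, Duhamel's formula gives
\[
 \Big(\sum_j\chi(\lambda_j)\Big)^{\cdot\cdot}=\sum_j\chi'(\lambda_j)(\ddot\Delta f_j,f_j)
 +\sum_{j,k}\frac{\chi'(\lambda_j)-\chi'(\lambda_k)}{\lambda_j-\lambda_k}\,(\dot\Delta f_j,f_k)^2,
\]
where the quotient means $\chi''(\lambda_j)$ if $\lambda_j=\lambda_k$. The constant function does not
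contribute, since all our operators kill it. By the Mellin transform, the same formula holds for $\chi(\lambda)=\lambda^{-s}$ with $s$ large.

Integrating by parts twice, we get
\[
 \int\nabla^2\phi\,(\nabla f_j,\nabla f_j)=\tfrac12\int(a-1)\big(\lambda_jf_j^2-|\nabla f_j|^2\big)
 =\tfrac12\lambda_j(\sigma_{0j}-\sigma_{1j}).
\]
So \eqref{var2} becomes $\sum_i(\ddot\Delta_if_j,f_j)=\lambda_j(2\sigma_{0j}+2\sigma_{1j}-1)$.
Put $\vartheta_{jk}=\frac12\log(\lambda_j/\lambda_k)$. For large $s$ we obtain
\begin{equation}\label{step1}
 \frac1s\,\Box\zeta(s)=\zeta(s)-2S_0(s)-2S_1(s)
 +\sum_{j,k}\frac{w_{jk}}{(\lambda_j\lambda_k)^{s/2}}\,
 \frac{\sinh(s+1)\vartheta_{jk}}{\sinh\vartheta_{jk}} .
\end{equation}

\medskip
{\bf Step 2: continuation of the double sum.} By \eqref{wsums} and the symmetry of $w$,
\begin{align*}
 \sum_{j,k}\frac{w_{jk}}{(\lambda_j\lambda_k)^{s/2}}\cosh s\vartheta_{jk}&=S_1(s),\\
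 \sum_{j,k}\frac{w_{jk}}{(\lambda_j\lambda_k)^{s/2}}\cosh(2-s)\vartheta_{jk}&=S_0(s)-S_2(s).
\end{align*}
Put $c(s)=s(s+1)/6$ and $b(s)=s+1-c(s)$. Define $R_s$ by
\[
 \frac{\sinh(s+1)\vartheta}{\sinh\vartheta}=b(s)\cosh s\vartheta+c(s)\cosh(2-s)\vartheta+R_s(\vartheta).
\]
The left side and the sum of the first two terms on the right have the same expansion
$(s+1)+\frac16s(s+1)(s+2)\vartheta^2+O(\vartheta^4)$. Hence $|R_s(\vartheta)|\leq C\vartheta^4e^{C|\vartheta|}$,
locally uniformly in $s\in\C$. Note also that $R_1$ vanishes identically.

\begin{claim}
The series $\mathcal R(s)=\sum_{j,k}w_{jk}(\lambda_j\lambda_k)^{-s/2}R_s(\vartheta_{jk})$ converges absolutely
and locally uniformly for $\operatorname{Re}s>0$. In particular, it is holomorphic there, and $\mathcal R(1)=0$.
\end{claim}

\pf The operators $T_i=G^{1/2}D_iG^{1/2}$ are scalar pseudodifferential operators of order 0, and $w_{jk}=\sum_i(T_if_j,f_k)^2$.
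The $N$-fold commutator of $T_i$ with $\Delta$ has order $N$. Applying it to $f_j$, we get
\[
 \sum_kw_{jk}(\lambda_k-\lambda_j)^{2N}\leq C_N\lambda_j^N .
\]
By symmetry it suffices to sum over $\lambda_k\geq\lambda_j$. Put $\xi=\lambda_k/\lambda_j-1$.
Then $|R_s(\vartheta_{jk})|\leq C(\xi^4+\xi^{2N})$ for some $N\geq2$. So the series is majorized by
$C\sum_j\lambda_j^{-\operatorname{Re}s-2}$, which converges by Weyl's law. \epf

{\bf Step 3: the value at $s=1$.} The heat expansion can be differentiated with respect to parameters. Hence $\Box$ commutes with
the analytic continuation of $\zeta(s)$. We continue \eqref{step1} to $s=1$, where $b=\frac53$ and $c=\frac13$:
\[
 \Box\zeta(1)=\zeta(1)-\tfrac53S_0(1)-\tfrac13S_1(1)-\tfrac13S_2(1).
\]
Substituting \eqref{Svalues}, we obtain
\[
 (\Box+1)\zeta(1)=-\tfrac16(a,G\epsilon)+\tfrac16\big(a,G(\epsilon-\rho)\big)-\tfrac13S_2(1).
\]
The terms with $\epsilon$ cancel. By \eqref{trF}, what remains is $-\frac1{24}\Tr F$. Theorem \ref{zeta-eq} is proven. \epf

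\section{Behaviour near the walls.}\label{walls}

Let $P_0$ be a simple wall point, with roots $\pm\delta$. Consider a sequence $(P,x)\to(P_0,x_0)$
in $\mathcal P^\circ$. We omit the index and pass to subsequences freely. Put $r=r_\delta$ and $\tilde g=g/r$.
Objects attached to $\tilde g$ carry a tilde. We use two known facts.

\medskip
(a) The diameters of the metrics $g$ are bounded. In fact, these metrics converge to the orbifold
metric with period $P_0$ (\cite{Kob}, \cite{An}).

(b) A complete hyperk\"ahler 4-manifold with Euclidean volume growth and square integrable curvature is ALE (\cite{BKN}).
It is therefore diffeomorphic to the minimal resolution of $\C^2/\Gamma$, for a finite group $\Gamma\subset SU(2)$.
It is flat $\R^4$ if $\Gamma=1$, and an Eguchi--Hanson space if $\Gamma=\pm1$ (\cite{Kr}).

\begin{claim}\label{bubble}
The metrics $\tilde g$ have bounded curvature, and their injectivity radii are bounded below. For suitable base points $o$,
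they converge smoothly to the Eguchi--Hanson space whose central sphere has area 2 and class $\pm\delta$.
For base points whose $\tilde g$-distance to $o$ tends to infinity, they converge to flat $\R^4$.
\end{claim}

\pf By (a) and the Bishop--Gromov inequality, $g$-balls of radius $s\leq1$ have volume at least $cs^4$.
Let $\kappa=\max|\Rm|$, attained at $o$. The class $\delta$ is represented by a holomorphic curve of area $2r\to0$.
This is impossible in bounded geometry, so $\kappa\to\infty$.

Since $\int\epsilon=24$, the pointed metrics $\kappa g$ converge to a non-flat space as in (b).
An exceptional sphere in this limit gives roots $\delta'$ with $r_{\delta'}=O(1/\kappa)$.
The walls are locally finite and $P_0$ is simple, so $\delta'=\pm\delta$ eventually.
Two different exceptional spheres have intersection number 0 or $\pm1$, so there is only one.
The limit is thus an Eguchi--Hanson space, and $2r\kappa$ tends to the area of its central sphere.
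This proves the first two assertions.

A non-flat limit far from $o$ would contain a sphere of class $\pm\delta$
disjoint from the first one, which is absurd. \epf

\begin{proposition}\label{asym}
As $(P,x)\to(P_0,x_0)$, we have
\[
 rF\to\frac{\langle\delta,x_0\rangle^4}{6\pi},\qquad r\,\zeta(1)\to0 .
\]
\end{proposition}

\pf By (a) and the heat kernel and eigenvalue estimates of Li and Yau (\cite{LY}), we have
$0\leq K_t(p,p)-1\leq Ct^{-2}$ and $|G(p,p')|\leq C\,d(p,p')^{-2}$.
After rescaling,
\begin{equation}\label{LY}
 0\leq\tilde K_t(p,p)-r^2\leq Ct^{-2},\qquad |\tilde G(p,p')|\leq C\,\tilde d(p,p')^{-2}.
\end{equation}

The measure $a\mu=\tilde a\tilde\mu$ does not change under rescaling, and $\tilde G(p,p')=rG(p,p')$.
So $rF$ is the Green energy of this measure for the metric $\tilde g$.
By Claim \ref{bubble} and elliptic estimates, $\tilde a$ is bounded, and $\alpha$ converges
on each pointed limit to an $L^2$ harmonic form. There are no such non-zero forms on $\R^4$.

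Hence, given $\beta>0$, there is a radius $R$ such that eventually $\tilde a\leq\beta$ outside the $\tilde g$-ball $B(o,R)$.
By \eqref{LY} and Bishop's inequality, a density of mass at most 1 which is bounded by $\beta$ has potential $O(\sqrt\beta)$.
By \eqref{LY} again, $\tilde G$ converges to the decaying Green function of the Eguchi--Hanson space.
Therefore $rF$ tends to the Green energy of the limit form on this space.

Let $\varrho\geq b$ be the standard radial coordinate on the Eguchi--Hanson space. Then $|d\varrho|^2=1-b^4/\varrho^4$,
the radial volume element is $\pi^2\varrho^3d\varrho$, and the central sphere has area $\pi b^2=2$.
The space of $L^2$ harmonic 2-forms is one-dimensional. The form with period 2 on the central sphere has
square norm $4b^4/(\pi^2\varrho^8)$, of total mass 1. The potential of this density is $1/(2\pi^2\varrho^2)$, and its energy is
\[
 \int_b^\infty\frac1{2\pi^2\varrho^2}\cdot\frac{4b^4}{\varrho^5}\,d\varrho=\frac1{3\pi^2b^2}=\frac1{6\pi}.
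\]
The limit of $\alpha$ has period $\pm2\langle\delta,x_0\rangle$. This proves the first assertion.

By \eqref{mheat},
\[
 r\,m(p)=\int_0^\infty\big(\tilde K_t(p,p)-r^2-(4\pi t)^{-2}\big)\,dt .
\]
For $t\leq1$ the integrand is uniformly bounded, since $\tilde g$ is Ricci-flat and has bounded geometry.
For $t\geq1$ it is $O(t^{-2})$, by \eqref{LY}. So $rm$ is bounded. By Claim \ref{bubble} and dominated convergence,
$rm(p)\to0$ whenever $\tilde d(o,p)\to\infty$. A $\tilde g$-ball of fixed radius has $\mu$-volume $O(r^2)$.
Hence $r\zeta(1)=\int rm\to0$. \epf

The next lemma allows us to ignore the points where several walls meet.

\begin{lemma}\label{removal}
Let $f$ be a smooth function on $\mathcal P^\circ$ with $\Box f=cf$, where $c$ is a constant.
Assume that $f=o(1/r_\delta)$ at each simple wall point. Then, on every leaf which meets $\mathcal P^\circ$,
the function $f$ extends to a smooth solution of the same equation on the whole leaf.
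\end{lemma}

\pf In dimension 3, an isolated singularity of order $o(1/\mathrm{dist})$ is removable.
This settles the case of a leaf whose wall points are all simple.

In general, take a wall point of $\HH_W$ and a ball $B\subset\HH_W$ around it whose closure contains no other wall point.
Choose $B$ so small that the Dirichlet problem for $\Box-c$ is uniquely solvable.
Non-simple wall points have codimension 6, and leaves have dimension 3. So there are elements $\gamma\in SO(V)$,
tending to 1, such that $\gamma\HH_W$ has only simple wall points. On $\gamma B$, the function $f$
solves the Dirichlet problem with its own boundary values. These values converge as $\gamma\to1$.
By continuity of $f$ on $\mathcal P^\circ$, its restriction to the punctured ball $B$ coincides with the solution of the limit Dirichlet problem. \epf

\section{Theta integrals.}\label{theta}

In this section we use the construction of \cite{HM} and \cite{Bor}. Put $u=4\pi\tau_2$, so that $\widehat E_2=E_2-12/u$.
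The operators
\[
 \mathsf L=\frac{u^2}{2\pi i}\frac\partial{\partial\bar\tau},\qquad
 \mathsf R=\frac1{2\pi i}\frac\partial{\partial\tau}-\frac{l}{u}
\]
take modular functions of weight $l$ to those of weights $l-2$ and $l+2$. On a product of a holomorphic
function and a function of $u$, the operator $\mathsf L$ acts on the second factor as $u^2\partial_u$.
On functions of $u$, the operator $\frac1{2\pi i}\partial_\tau$ acts as $-\partial_u$. In particular,
\begin{equation}\label{LR}
 \mathsf L\widehat E_2=12,\qquad \mathsf R\,\eta^{-24}=-\widehat E_2\,\eta^{-24}.
\end{equation}

Let $H_k(z)=\exp(-\partial_z^2/4u)\,z^k$ be the Hermite polynomials. Thus
\[
 H_0=1,\qquad H_2=z^2-\frac1{2u},\qquad H_4=z^4-\frac{3z^2}u+\frac3{4u^2}.
\]
For a pointed plane $(P,x)$ and even $k$, put
\[
 \theta_k=u^{3/2}\sum_{v\in\Lambda}H_k\big(\langle v,x\rangle\big)\,e^{-ur_v^2}\,e^{-2\pi i\,q(v)\tau}.
\]
The lattice $\Lambda$ is even and unimodular. Hence $\theta_k$ transforms under $SL(2,\Z)$ with weight $8+k$
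(\cite{Bor}, Theorem 4.1, after complex conjugation). Replacing $1/u$ in $H_k$ by $-q(x)/u$, we extend $\theta_k$
to a homogeneous polynomial of degree $k$ in $x$.

\begin{lemma}\label{kernels}
We have $(\Box+1-k^2)\,\theta_k=-4\,\mathsf L\theta_{k+2}$ and $\Tr\theta_4=12\,\mathsf R\theta_2$.
\end{lemma}

\pf Both identities hold term by term. Fix $v$, and put $z=\langle v,x\rangle$, $v_i=\langle v,e_i\rangle$,
$r^2=\sum v_i^2$. Along the $i$-th geodesic, $\dot v_i=z$ and $\dot z=v_i$. Writing $H=H_k$, we get
\[
 e^{ur^2}\,\Box\big(He^{-ur^2}\big)=r^2\big(H''-4uzH'+(4u^2z^2-2u)H\big)+3zH'-6uz^2H .
\]
Recall that $H_{k+1}=(z-\partial_z/2u)H_k$ and $H_k'=kH_{k-1}$. So the right side equals
\[
 (4u^2r^2-6u)H_{k+2}-3(k+1)H_k .
\]
On the other hand, $4u^2\partial_uH_{k+2}=H_{k+2}''$, and therefore
\[
 -4u^{1/2}e^{ur^2}\partial_u\big(u^{3/2}H_{k+2}e^{-ur^2}\big)=(4u^2r^2-6u)H_{k+2}-(k+1)(k+2)H_k .
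\]
The second expression exceeds the first by $(1-k^2)H_k$. This proves the first identity.

The gradient of $z$, as a function of $x\in P^\perp\cong\R^{19}$, has square norm $\nu=r^2-q(v)$. Hence
\[
 \Tr H_4=12\,\nu H_2-\frac{138z^2}u+\frac{63}{u^2}
 =12\Big(\Big(\nu-\frac{23}{2u}\Big)H_2-\partial_uH_2\Big).
\]
The last bracket is the result of applying $\mathsf R$, in weight 10, to the corresponding term of $\theta_2$. \epf

Let $\psi\in\eta^{-24}\,\C[\widehat E_2,E_4]$ have weight $-8-k$. Write $\psi=\sum_{l\geq-1}\psi_l(u)e^{2\pi il\tau}$,
where the $\psi_l$ are polynomials in $1/u$. Then
\begin{equation}\label{const}
 \int_0^1\psi\,\theta_k\,d\tau_1=u^{3/2}\sum_{q(v)\geq-1}\psi_{q(v)}(u)\,H_k\big(\langle v,x\rangle\big)\,e^{-ur_v^2}.
\end{equation}
For $P\in\Gr^\circ$, the sum of the terms with $v\neq0$ decays exponentially in $u$, locally uniformly
in $(P,x)$ and with all derivatives. The term $v=0$ is a finite combination of half-integer powers of $u$.

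\begin{definition}
As $T\to\infty$, the integral $\int_{\mathcal F_T}\psi\,\theta_k\,u^{-2}d\tau_1du$ is the sum of a constant,
finitely many half-integer powers of $T$, and an exponentially small term. We denote the constant by $\Phi_k(\psi)$.
It is a smooth $O(\Lambda)$-invariant function on $\mathcal P^\circ$.
\end{definition}

By Stokes' formula, we may move $\mathsf L$ or $\mathsf R$ from one factor of the integrand to the other, with a change of sign.
Indeed, the sides of $\mathcal F_T$ cancel by modularity. The integral over $\tau_2=T$ has the form \eqref{const},
up to an integer power of $u$, and so contributes no constant. Thus Lemma \ref{kernels} and \eqref{LR} give
\begin{equation}\label{Phi-eq}
 (\Box+1-k^2)\,\Phi_k(\psi)=4\,\Phi_{k+2}(\mathsf L\psi),\qquad
 \Tr\Phi_4(\eta^{-24})=12\,\Phi_2(\widehat E_2\,\eta^{-24}).
\end{equation}
Define
\[
 F^*=\frac1{12\pi^{3/2}}\,\Phi_4(\eta^{-24}),\qquad
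 Z^*=\frac1{2304\,\pi^{3/2}}\,\Phi_0\bigg(\frac{E_4-\widehat E_2^{\,2}}{\eta^{24}}\bigg).
\]
For the form $\psi$ which defines $Z^*$, we have
\begin{equation}\label{coeffs}
 \psi_{-1}=\frac{24}u-\frac{144}{u^2},\qquad \psi_0=288+O(1/u).
\end{equation}
Since $u^{-1/2}du=2\sqrt\pi\,\tau_2^{-1/2}d\tau_2$, the function $Z^*$ is the right side of Theorem \ref{main}.

To state a bound on $Z^*$, fix a base point $P_*\in\Gr^\circ$. Every $P$ defines a Euclidean norm $|v|_P^2=2r_v^2-q(v)$ on $V$.
Write $P=\gamma P_*$ with $\gamma\in SO^+(V)$. With respect to $|\cdot|_{P_*}$, the singular values of $\gamma$ are
$e^{\pm t_1},e^{\pm t_2},e^{\pm t_3}$ and 1, where $t_i\geq0$. Put
\[
 N(P)=e^{t_1+t_2+t_3}=\|\wedge^3\gamma\|.
\]
The operator norm is submultiplicative. So moving a distance $t$ along a leaf multiplies $N$ by at most $e^t$.

\begin{proposition}\label{lifts}
The following statements hold.

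(i) $\Box F^*=15F^*$ and $(\Box+1)Z^*=-\frac1{24}\Tr F^*$.

(ii) Near a simple wall point, $F^*=\langle\delta,x\rangle^4/(6\pi r_\delta)+O(1)$.

(iii) $|Z^*|\leq CN^2$ on $\Gr^\circ$.
\end{proposition}

\pf (i) Apply \eqref{Phi-eq}, using $\mathsf L\eta^{-24}=0$ and $\mathsf L(E_4-\widehat E_2^{\,2})=-24\widehat E_2$.
Both sides of the second equation are equal to $-\Phi_2(\widehat E_2\eta^{-24})/(24\pi^{3/2})$.

(ii) Only the terms $v=\pm\delta$ of \eqref{const} give an unbounded contribution to $\Phi_4(\eta^{-24})$. With $z=\langle\delta,x\rangle$, it is
\[
 2\int_{4\pi}^\infty u^{-1/2}H_4(z)\,e^{-ur_\delta^2}\,du=\frac{2\sqrt\pi\,z^4}{r_\delta}+O(1).
\]

(iii) Let $\Sigma=\sum_{v\in\Lambda}e^{-|v|_P^2}$. Counting lattice points in ellipsoids, we get $\Sigma\leq CN$.
Also $|v|_P\geq c/N$ for all $v\neq0$ in $\Lambda$. The integral over $\mathcal F_1$ is $O(\Sigma)$.
For $u\geq4\pi$ we integrate \eqref{const} term by term, using $r_v^2=\frac12(|v|_P^2+q(v))$ and $|\psi_l|\leq Ce^l$.
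\begin{itemize}
\item A vector with $q(v)\geq1$ contributes $O(e^{-|v|_P^2})$.
\item A root also contributes $O(e^{-|v|_P^2})$, since $\psi_{-1}=O(1/u)$.
\item A non-zero isotropic vector contributes $O(e^{-|v|_P^2}/|v|_P)$.
\item The zero vector contributes a constant.
\end{itemize}
The total is $O(N\Sigma)=O(N^2)$. \epf

\section{Computing the Green energy.}\label{compF}

In this section we prove the formula suggested by \cite{KOP} and \cite{LSWY}. We check it on a dense set of leaves.

\begin{claim}\label{dense}
Among the subspaces $W\subset V$ of signature $(3,1)$, those which are rational and contain no non-zero rational
isotropic vector are dense.
\end{claim}

\pf The space $\Lambda\otimes\Q_3$ contains four orthogonal hyperbolic planes. Hence it contains every non-degenerate
quadratic space of dimension 4, including the anisotropic one. Anisotropy is an open condition in the 3-adic Grassmannian.
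It remains to approximate a real basis and a 3-adic basis simultaneously by rational vectors. \epf

\begin{proposition}\label{Fequal}
$F=F^*$.
\end{proposition}

\pf Put $f=F-F^*$. By Propositions \ref{F-eq}, \ref{asym} and \ref{lifts}, it satisfies the assumptions of Lemma \ref{removal} with $c=15$.
Let $W$ be as in Claim \ref{dense}, and suppose that $\HH_W$ meets $\mathcal P^\circ$.
A subgroup of finite index in $O(W\cap\Lambda)$ preserves the sheet $\HH_W$ and extends to $\Lambda$ by the identity on $W^\perp$.
Since $W$ is anisotropic, this subgroup acts cocompactly on $\HH_W$ (\cite{Bo}).

The extension of $f$ to $\HH_W$ is invariant, so it attains its maximum and its minimum.
As $\Box f=15f$, the maximum is non-positive and the minimum is non-negative. Hence $f=0$ on a dense
subset of $\mathcal P^\circ$, and by continuity everywhere. \epf

\section{Computing $\zeta(1)$.}\label{compZ}

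Put $f=\zeta(1)-Z^*$. This is an $O(\Lambda)$-invariant function on $\Gr^\circ$, and we have to show that it vanishes.
By Theorem \ref{zeta-eq} and Propositions \ref{lifts} and \ref{Fequal},
\[
 (\Box+1)f=0 .
\]
By Propositions \ref{asym} and \ref{lifts} (iii), Lemma \ref{removal} applies to $f$.

The argument of Section \ref{compF} does not work here, because the sign of the eigenvalue is wrong.
We use instead the fact that $f$ does not depend on $x$.
The radial solution of $(\Box+1)\Xi=0$ with $\Xi(0)=1$ is
\[
 \Xi(t)=\frac t{\sinh t}=1-\frac{t^2}6+\frac{7t^4}{360}-\dots
\]
Hence, for $(P,x)\in\mathcal P^\circ$, the mean of $f$ over the sphere $S_t(P,x)$ of radius $t$ in the leaf is
\begin{equation}\label{mean}
 \frac1{|S_t|}\int_{S_t(P,x)}f=\Xi(t)\,f(P).
\end{equation}

\begin{lemma}\label{L2}
The function $f$ is square integrable on $O(\Lambda)\backslash\Gr$.
\end{lemma}

\pf The Ricci curvature is non-negative, so $K_t(p,p)\geq(4\pi t)^{-2}$ by the theorem of Cheeger and Yau \cite{CY}.
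Also $K_t(p,p)\geq1$. So the integrand in \eqref{mheat} is at least $-\min(1,(4\pi t)^{-2})$, and $\zeta(1)\geq-1/(2\pi)$.
Write $f=f^+-f^-$. By Proposition \ref{lifts} (iii), $f^-\leq CN^2$.

Let $P,P'\in\Gr^\circ$ lie at distance $t$ on one leaf. Let $B'$ be the ball of radius 1 around $P'$,
and $B\supset B'$ the ball of radius $t+1$ around $P$, both taken in this leaf. The volume of $B$ is $O(e^{2t})$. By \eqref{mean},
\[
 f^+(P')\leq C\int_{B'}f^+\leq C\int_Bf+C\int_Bf^-\leq Ce^{2t}f^+(P)+Ce^{4t}N(P)^2 .
\]
Hence such a move multiplies $f^++N^2$ by at most $Ce^{4t}$.

By the Cartan decomposition, every $P$ is reached from $P_*$ by three moves of the form \eqref{geod},
of lengths $t_1,t_2,t_3$. For almost all $P$, the intermediate points can be taken in $\Gr^\circ$.
Indeed, lying on a given wall is an analytic condition on the parameters, and it fails when all $t_i$ vanish.
Therefore $|f|\leq CN^4$ almost everywhere.

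By reduction theory (\cite{Bo}), the quotient is covered by finitely many Siegel sets.
The group $SO(V)$ has rational rank 3, and the sum of its positive restricted roots, with multiplicities, is $20t_1+18t_2+16t_3$.
So a Siegel set has coordinates $t_1,t_2,t_3$ which are bounded below, and further coordinates which range over a compact set.
Its volume density is $O(e^{-20t_1-18t_2-16t_3})$, and $N=O(e^{t_1+t_2+t_3})$ on it. Hence $N^8$ is integrable. \epf

\noindent{\bf Proof of Theorem \ref{main}:} Let $\mathcal G=SO^+(V)$ and $\Gamma=\mathcal G\cap O(\Lambda)$.
The stabilizer of $P_*$ is $SO(3)\times SO(19)$. By Lemma \ref{L2}, we may regard $f$ as a vector
in the unitary representation $L^2(\Gamma\backslash\mathcal G)$, fixed by this stabilizer.

Fix a basis $e_1,e_2,e_3$ of $P_*$ and a vector $x$ as in Section \ref{periods}. Let $\gamma_t\in\mathcal G$ be the hyperbolic
rotation \eqref{geod} in the plane spanned by $e_1$ and $x$. Averaging over $SO(3)$ and using \eqref{mean}, we find that
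the matrix coefficient of $f$ is
\[
 (\gamma_tf,f)_{L^2(\Gamma\backslash\mathcal G)}=\Xi(t)\,\|f\|^2 .
\]

Now restrict the representation to the subgroup $SO^+(1,19)$ which fixes $e_2$ and $e_3$. Each element of this subgroup
lies in $SO(19)\,\gamma_t\,SO(19)$ for some $t$. Suppose that $f\neq0$. Then $\Xi(\operatorname{dist}(y,y'))$ is a smooth
positive definite kernel on the hyperbolic space of dimension $d=19$.

Let $\mathcal D$ be the Laplace--Beltrami operator of this space. Applying $\mathcal D$ in each of the two variables
preserves positive definiteness. Evaluating on the diagonal, we get $(\mathcal D^2\Xi)(0)\geq0$.
On radial functions, $\mathcal D=\partial_t^2+(d-1)\coth t\;\partial_t$. The Taylor series of $\Xi$ gives
\[
 (\mathcal D^2\Xi)(0)=2d\,\Big(4(d+2)\cdot\frac7{360}-\frac{d-1}9\Big)=\frac{d\,(8-d)}{15}.
\]
For $d=19$ this number is negative, a contradiction. Hence $f=0$ almost everywhere, and by continuity on all of $\Gr^\circ$.
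Theorem \ref{main} is proven. Together with Proposition \ref{local}, it implies Theorem \ref{robin}. \epf

\noindent{\bf Proof of Corollary \ref{orbifold}:} In \eqref{const}, remove the roots orthogonal to $P_0$.
What remains of $Z^*$ is smooth near $P_0$. By \eqref{coeffs}, a pair $\pm\delta$ of removed roots contributes
\[
 \frac2{2304\,\pi^{3/2}}\int_{4\pi}^\infty\big(24u^{-3/2}-144u^{-5/2}\big)e^{-ur_\delta^2}\,du .
\]
Up to an entire function of $r_\delta^2$, this equals
\[
 \frac{24\,\Gamma(-\frac12)\,r_\delta-144\,\Gamma(-\frac32)\,r_\delta^3}{1152\,\pi^{3/2}}
 =-\frac{r_\delta+4r_\delta^3}{24\pi}=-\frac{A_\delta+A_\delta^3}{48\pi}. \qquad\blacksquare
\]

\end{document}
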